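\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand\cE{{\mathcal E}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\bA{{\mathbb A}}
\newcommand\bL{{\mathbb L}}
\newcommand\bP{{\mathbb P}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\Ga{\mathbb{G}_a}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\an{\mathrm{an}}
\newcommand\diag{\operatorname{diag}}
\newcommand\Spec{\operatorname{Spec}}

\title{Algebraic structures on non-archimedean affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
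Let $K$ be a complete non-archimedean field with a non-trivial absolute
value. It is known that an algebraic group over $K$ is affine as soon as
its analytification is Stein. We show that, for every $n\geq 6$, there
is a smooth non-affine variety over $K$ whose analytification is
isomorphic to the analytic affine space of dimension $n$. There are in
fact uncountably many such varieties, pairwise non-isomorphic. We also
construct two non-isomorphic smooth affine varieties over $K$ with
isomorphic analytifications.
\end{abstract}

\maketitle

\section{Introduction}

A proper algebraic variety is determined by its analytic space. Over the
complex numbers this fails for open varieties: by an example of Serre,
the universal vector extension of an elliptic curve has only constant
regular functions, and yet it is biholomorphic to $(\mathbb C^*)^2$. See
\cite[Ch.~VI]{Ha70} and \cite{Ne88} for such examples, and \cite{Za00}
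for the problem of recognizing complex affine space. Serre's example has
no counterpart among algebraic groups over a non-archimedean field.
Indeed, Maculan \cite{Ma20} raised the question of whether every
non-archimedean Stein variety is affine, and proved that this is so for
algebraic groups. The question was pursued by Maculan and Poineau in
\cite{MP23}.

Let us fix our conventions. Throughout, $K$ is a field of arbitrary
characteristic, complete for a non-trivial non-archimedean absolute
value. A variety is a separated scheme of finite type over a field. If
$Z$ is a variety over $K$, then $Z^{\an}$ is its analytic space in the
sense of \cite{Be90}, and $\cO(Z)\subset \cO(Z^{\an})$ are the rings of
regular and of analytic functions. We say that $Z$ is \emph{Stein} if
$Z^{\an}$ admits a closed embedding into some $\bA^{n,\an}$. We write
$[Z]$ for the class of $Z$ in the Grothendieck ring of varieties, and
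$\bL=[\bA^1]$.

The simplest Stein space is affine space itself, so that the most basic
case of Maculan's question reads as follows.
\[
\text{If $Z^{\an}\cong \bA^{n,\an}$, is $Z$ isomorphic to $\bA^n$, or at
least affine?}
\]
We prove that the answer is negative, over every $K$.

We obtain three results. The main one is Theorem \ref{thm:main}: for
every $n\geq 6$ there is a smooth, quasi-affine, non-affine variety whose
analytification is $\bA^{n,\an}$. If $K=\mathbb Q_p$, this variety can be
defined over $\mathbb Q$. Next we show that one obtains in this way as
many pairwise non-isomorphic varieties as $K$ has elements, see Theorem
\ref{thm:many}. Lastly, in Theorem \ref{thm:affine} we show that smooth
\emph{affine} varieties are not determined by their analytifications
either. We do not know whether the bound $n\geq 6$ is optimal, nor
whether an affine variety other than $\bA^n$ can have analytification
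$\bA^{n,\an}$.

The transcendental functions that we need come from $q$-difference
equations. Birkhoff \cite{Bi13} classified these equations over
$\mathbb C$ by matrices of theta functions. For the family of rank two
considered by Jimbo and Sakai \cite{JS96}, the resulting space of
matrices was studied by Ohyama, Ramis and Sauloy \cite{ORS20} and by
Joshi and Roffelsen \cite{JR22}. We carry Birkhoff's construction over to
affinoid algebras (Theorem \ref{thm:birkhoff}). This produces a quartic
cone on which two coordinates generate the unit ideal analytically, but
not algebraically. We then use the equation of the cone to define a
$\Ga$-torsor $X$ over Winkelmann's quotient of $\bA^5$ (see \cite{Wi90}),
and we pass from the cone to $X$ by Tougeron's form of the implicit
function theorem (Theorem \ref{thm:unit}). Danielewski's fibre product
argument \cite{Da89} finally identifies $(X\times\bA^1)^{\an}$ with
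$\bA^{6,\an}$.

Our results are not compatible with \cite[Thm.~2]{MP23}, which asserts in
particular that the algebraic sections of a vector bundle on a variety
over $K$ are dense in the analytic ones. That assertion does not hold as
stated. Example \ref{ex:density} is a short counterexample, independent
of the rest of the paper; see also Remark \ref{rem:density}. We make no
use of \cite{MP23}.

\section{Preliminaries}

We begin with some standard facts on analytic spaces and theta functions,
and with Winkelmann's quotient. We then describe a moduli space of
$q$-difference equations, first algebraically and then analytically. All
affinoid algebras are assumed to be strictly affinoid.

\begin{theorem}[Kiehl \cite{Ki67}, K\"opf \cite{Ko74}]
\label{thm:kiehl}
(1) If $Z$ is an affine variety over $K$, then every coherent sheaf on
$Z^{\an}$ has vanishing higher cohomology.

\noindent (2) If $Z$ is a projective scheme over an affinoid $K$-algebra,
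then analytification is an equivalence between the categories of coherent
sheaves on $Z$ and on $Z^{\an}$.
\qed
\end{theorem}

\begin{remark}
\label{rem:points}
Let $R$ be an affinoid algebra, with associated analytic space $S$. By
(2), every morphism $S\to\bP^{1,\an}$ is algebraic. It follows that if a
variety $Z$ is affine, or more generally affine over $\bP^1$, then the
morphisms $S\to Z^{\an}$ are exactly the elements of $Z(R)$.
\end{remark}

Let $q\in K$ with $0<|q|<1$, and let $E$ be the Tate curve, so that
$E^{\an}=\Gm^{\an}/q^{\bZ}$ (see \cite[\S 5.1]{FP04}). Given $d\in\bZ$
and $\kappa\in K^*$, the analytic solutions of
\[
f(qx)=\kappa\,(-x)^{-d}f(x)
\]
are the sections of a line bundle $L(d,\kappa)$ of degree $d$ on $E$. One
has $L(d,\kappa)\cong L(d,\kappa')$ if and only if
$\kappa/\kappa'\in q^{\bZ}$. Moreover,
$\cO_E([y_1]+\dots+[y_d])\cong L(d,y_1\cdots y_d)$ for all $y_i\in K^*$.

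\begin{example}
\label{ex:density}
Let $Z$ be obtained from $\bP^1\times\Gm$ by identifying $(0,x)$ with
$(\infty,qx)$. It is a variety, namely a $\Gm$-torsor over a nodal cubic.
The gluing condition $f(\infty,qx)=x^{-1}f(0,x)$ defines a line bundle on
$Z$. Its sections are constant along $\bP^1$, so they are the functions
on $\Gm$ with $f(qx)=x^{-1}f(x)$. No non-zero Laurent polynomial
satisfies this equation, but the analytic function
$\sum_{n\in\bZ}q^{n(n-1)/2}x^n$ does. Thus the algebraic sections are not
dense in the analytic ones.
\end{example}

The next observation will allow us to distinguish our varieties from one
another.

\begin{proposition}
\label{prop:trivial}
Let $k\subset K$ be a subfield on which the absolute value is trivial,
and let $Z$ be a variety over $k$. Then the inclusion
$\cO(Z)\subset\cO(Z_K^{\an})$ has an $\cO(Z)$-linear retraction.
\end{proposition}

\begin{proof}
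The elements of absolute value $<1$ form a $k$-subspace of $K$ that does
not contain $1$. Let $\rho:K\to k$ be a linear form that vanishes on this
subspace, with $\rho(1)=1$. Applying $\rho$ to the coefficients of an
entire power series gives a polynomial over $k$. This operation commutes
with multiplication by, and substitution of, polynomials over $k$.
Indeed, this is clear for polynomials and for series whose coefficients
all have absolute value $<1$, and every entire series is a sum of one of
each kind.

If $Z\subset\bA^m$ is closed with ideal $I$, then
$\cO(Z_K^{\an})=\cO(\bA^{m,\an})/I\cO(\bA^{m,\an})$ by Theorem
\ref{thm:kiehl}. We thus obtain a retraction for affine $Z$, which is
functorial in $Z$. The general case follows by gluing.
\end{proof}

Consider the smooth affine quadric $Q$ and its open subset $Q^\circ$
given by
\[
Q=\{us+vt=w(w-1)\}\subset\bA^5,\qquad
Q^\circ=Q\setminus\{u=v=w=0\}.
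\]

\begin{proposition}[Winkelmann \cite{Wi90}]
\label{prop:winkelmann}
There is a $\Ga$-torsor $W\to Q^\circ$ with $W\cong\bA^5$. Moreover,
there are $y_1,y_2,y_3\in\cO(W)$ on which $\tau\in\Ga$ acts by
\[
(y_1,y_2,y_3)\mapsto (y_1,y_2,y_3)+\tau\,(u,v,w).
\]
\end{proposition}

\begin{proof}
Let $W\subset\bA^6$ be the hypersurface $w=1+vy_1-uy_2$. The vector
$g=(u,v,w)$ vanishes nowhere on $W$. Define $s,t$ by means of the cross
product $g\times y=(s,t,1-w)$. The equation of $Q$ says that
$g\cdot(s,t,1-w)=0$. Since the Koszul complex of $g$ is exact on
$Q^\circ$, the solutions $y$ of $g\times y=(s,t,1-w)$ form a torsor under
the multiples of $g$.
\end{proof}

From now on we fix $\varpi\in K$ with $0<|\varpi|<1$, and we set
\[
q=\varpi^8,\quad (\lambda_1,\lambda_2)=(1,\varpi^{15}),\quad
(\mu_1,\mu_2)=(1,\varpi),\quad x_i=\varpi^{i-1}\ \ (1\leq i\leq 4).
\]
We use this choice only through the relation
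\begin{equation}
\label{eqn:fuchs}
\lambda_1\lambda_2=q\,\mu_1\mu_2\,x_1x_2x_3x_4
\end{equation}
and the conditions
\begin{equation}
\label{eqn:generic}
\frac{\lambda_1}{\lambda_2},\quad \frac{\mu_1}{\mu_2},\quad
\frac{x_k}{x_l},\quad \frac{\lambda_j}{\mu_i\,x_kx_l}\ \notin\ q^{\bZ}
\qquad (k\neq l).
\end{equation}
The latter are checked on the exponents modulo $8$. We write
$\lambda=\lambda_1+\lambda_2$, $\mu=\mu_1+\mu_2$,
$\Lambda=\diag(\lambda_1,\lambda_2)$, $M=\diag(\mu_1,\mu_2)$ and
$\Delta(x)=q\mu_1\mu_2\prod_i(x-x_i)$.

\begin{definition}
Let $F\in K[u,v,s,t]$ be the quartic form
\[
F=(vs+ut)(\lambda v^2+q\mu u^2-vs-qut)-q\mu_1\mu_2\prod_{i=1}^4(u-x_iv).
\]
We set $C=\{F=0\}\setminus\{u=v=0\}\subset\bA^4$ and
$U=C/\Gm\subset\bP^3$. The morphism $[u:v]:U\to\bP^1$ is affine, and we
denote by $\cO_U(1)$ the pull-back of $\cO_{\bP^1}(1)$.
\end{definition}

\begin{proposition}
\label{prop:cone}
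(1) The varieties $U$ and $C$ are smooth and irreducible, and
$[U]=\bL^2+6\bL+1$.

\noindent (2) The graded ring $\cO(C)=\bigoplus_{k\in\bZ}H^0(U,\cO_U(k))$
vanishes in negative degrees. In particular, $u,v,s,t$ generate a proper
ideal of $\cO(C)$.
\end{proposition}

\begin{proof}
(1) Put $v=1$ and $u=x$. Over $x\neq0$ the functions $\xi=s+xt$ and
$\xi'=\lambda+q\mu x^2-s-qxt$ can replace $s,t$ as coordinates, because
$q\neq1$. The equation becomes $\xi\xi'=\Delta(x)$. Since $\Delta$ has
simple roots, this is a smooth irreducible surface, of class
$(\bL-1)^2+4\bL$. For $(u,v)=(0,1)$ we have
$F=-(s-\lambda_1)(s-\lambda_2)$, and for $(u,v)=(1,0)$ we have
$F=-q(t-\mu_1)(t-\mu_2)$. Hence each of the two remaining fibres consists
of two disjoint lines, along which $U$ is smooth.

(2) Blow up the line $u=v=0$ in $\bP^3$. The exceptional divisor is
$\bP^1\times\bP^1$, with coordinates $([u:v],[s:t])$ and normal bundle
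$\cO(-1,1)$. Let $\overline U$ be the closure of $U$ in the blow-up, and
let $\pi:\overline U\to\bP^1$ be the extension of $[u:v]$. The
exceptional divisor cuts out on $\overline U$ the Cartier divisor
\[
D=\{(vs+ut)(vs+qut)=0\},
\]
whose complement is $U$. It is reduced, with two components of bidegree
$(1,1)$. Thus $\cO(mD)\otimes\pi^*\cO(k)$ has degree $k$ on both
components, for every $m\in\bZ$. If $k<0$, it has no non-zero section on
$D$. It follows that a section of $\cO_U(k)$ extends to $\overline U$ and
vanishes to infinite order along $D$. Hence it is zero.
\end{proof}

\begin{definition}
Let $R$ be a noetherian $K$-algebra, and let $\sigma$ be the automorphism
$x\mapsto qx$ of $\bP^1_R$. A \emph{framed module} over $R$ consists of a
vector bundle $\cE$ of rank two on $\bP^1_R$, a homomorphism
$\Phi:\sigma^*\cE\to\cE(2\infty)$, and bases of the fibres of $\cE$ at
$0$ and at $\infty$. We require that the zero scheme of $\det\Phi$ be the
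divisor $[x_1]+\dots+[x_4]$, that $\Phi$ have matrix $\Lambda$ at $0$,
and that $x^{-2}\Phi$ have matrix $M$ at $\infty$.
\end{definition}

The relation \eqref{eqn:fuchs} forces $\cE$ to have odd degree, so that
only one vector bundle occurs. Arinkin and Borodin \cite{AB06} use the
same device for additive difference equations.

\begin{proposition}
\label{prop:moduli}
There is a $\Gm^3$-torsor $\cM\to U$ such that $\cM(R)$ is the set of
isomorphism classes of framed modules over $R$, naturally in $R$.
\end{proposition}

\begin{proof}
Assume first that $R$ is a field. Consider the map
$f(x)\mapsto \kappa\prod_{i\in I}(x-x_i)f(qx)$ on $\cO(k\infty)$, where
$|I|$ is even. Its value at $0$ is $\kappa\prod_{i\in I}x_i$, and after
division by $x^{|I|}$ its value at $\infty$ is $\kappa q^k$. Applying
this to $\det\Phi$ and using \eqref{eqn:fuchs}, we get $\deg\cE=-1$. If a
line subbundle were stable under $\Phi$, then the restriction of $\Phi$
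to it would vanish at exactly two points $x_k,x_l$, and its fibres at $0$
and $\infty$ would be eigenlines. The same computation would then give
$\lambda_j/(\mu_ix_kx_l)\in q^{\bZ}$, contrary to \eqref{eqn:generic}.

Now write $\cE=\cO(k)\oplus\cO(-1-k)$ with $k\geq0$. If $k\geq1$, there
is no non-zero map $\cO(k)\to\cO(1-k)$, so $\cO(k)$ is stable under
$\Phi$. Hence $\cE\cong\cE_0=\cO\oplus\cO(-\infty)$. For general $R$, it
follows by cohomology and base change that $\cE\cong\cE_0$ locally on
$\Spec R$.

On $\cE_0$ we have $\Phi(f)=A(x)f(qx)$, where
$A=\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)$ is a
polynomial matrix with $\deg a,\deg d\leq2$, $\deg b\leq3$ and
$c=vx-u$. Since $\cO$ is not stable under $\Phi$ in any fibre, $u$ and
$v$ have no common zero. Denoting coefficients by subscripts, we have
\[
ad-bc=\Delta,\qquad a_0+d_0=\lambda,\qquad a_2+q^{-1}d_2=\mu.
\]
Let $J$ be the variety of all such matrices. For $A\in J$, the
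eigenvalues of $\Phi$ at $0$ are $\lambda_1\neq\lambda_2$, and those of
$x^{-2}\Phi$ at $\infty$ are $\mu_1\neq\mu_2$. Hence the framed modules
with underlying bundle $\cE_0$ form a $\Gm^4$-torsor
$\widetilde J\to J$.

Since $q\neq1$, the last two equations say that
\[
a=\ell+xm,\qquad d=\lambda+q\mu x^2-\ell-qxm
\]
for unique polynomials $\ell,m$ of degree $\leq1$. Put
$s=v\ell_0+u\ell_1$ and $t=vm_0+um_1$. The value at $(u,v)$ of the binary
quartic associated with $ad-\Delta$ is then $F(u,v,s,t)$. Thus $b$ exists
if and only if $F=0$, and it is then unique. We obtain a morphism
$J\to C$, which is a torsor for the translations of $\ell$ and $m$ by
multiples of $c$.

The automorphism group $G$ of $\cE_0$ is the product of the scalars and
the group $H$ of matrices
$h=\left(\begin{smallmatrix}e&h_0+h_1x\\0&1\end{smallmatrix}\right)$. It
acts by $A\mapsto h(x)A(x)h(qx)^{-1}$. If $e=1$, this replaces $(\ell,m)$
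by $(\ell+h_0c,m+h_1c)$. If $h_0=h_1=0$, it divides $(u,v,s,t)$ by $e$.
Hence $J\to U$ is a Zariski locally trivial $H$-torsor, and
$\widetilde J/H\to U$ is a $\Gm^4$-torsor on which the scalars act
diagonally. Therefore $\widetilde J$ is a Zariski locally trivial
$G$-torsor over the $\Gm^3$-torsor $\cM=\widetilde J/G$. By descent,
$\cM$ classifies the framed modules.
\end{proof}

Put $L_{ij}=L(2,\lambda_j/\mu_i)$. By \eqref{eqn:fuchs}, the line bundle
$L_{11}\otimes L_{22}=L_{12}\otimes L_{21}$ has a section $\vartheta$
with divisor $[x_1]+\dots+[x_4]$. Consider the affine variety
\[
V=\bigl\{(P,\kappa)\mathrel{:} P_{ij}\in H^0(E,L_{ij}),\
\kappa\in\Gm,\ \det P=\kappa\vartheta\bigr\}\subset\bA^8\times\Gm.
\]
The following is the non-archimedean form of Birkhoff's correspondence
\cite{Bi13}. It is the source of all the analytic isomorphisms in this
paper.

\begin{theorem}[Birkhoff correspondence over $K$]
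\label{thm:birkhoff}
There is an isomorphism $\cM^{\an}\cong V^{\an}$.
\end{theorem}

\begin{proof}
By Remark \ref{rem:points}, it suffices to give a bijection
$\cM(R)\to V(R)$, natural in the affinoid algebra $R$. By Theorem
\ref{thm:kiehl}, we may regard framed modules as analytic objects. All
the spaces below are analytic spaces over $R$. Put
\[
D_+=\sum_{i}\sum_{n\geq0}[q^{-n}x_i],\qquad
D_-=\sum_{i}\sum_{n\geq1}[q^{n}x_i].
\]
These divisors are disjoint by \eqref{eqn:generic}. An element of $V(R)$
is the same as a matrix $P$ of analytic functions on $\Gm$ such that
\begin{equation}
\label{eqn:P}
x^2M\,\sigma^*P=P\Lambda,\qquad \operatorname{div}(\det P)=D_++D_-.
\end{equation}

Let a framed module be given. We claim that there are unique
homomorphisms $\alpha:\cO^2\to\cE$ on $\bP^1\setminus\{\infty\}$ and
$\beta:\cE\to\cO^2$ on $\bP^1\setminus\{0\}$ that induce the given bases
at $0$ and $\infty$ and satisfy
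\begin{equation}
\label{eqn:solutions}
\Phi\circ\sigma^*\alpha=\alpha\Lambda,\qquad
\beta\circ\Phi=x^2M\,\sigma^*\beta.
\end{equation}
Indeed, extend the bases to small discs about $0$ and $\infty$, and write
there $\Phi=\Lambda+\sum_{k\geq1}A_kx^k$ and
$x^{-2}\Phi=M+\sum_{k\geq1}B_kx^{-k}$. For $\alpha=\sum\alpha_nx^n$ and
$\beta=\sum\beta_nx^{-n}$ with $\alpha_0=\beta_0=1$, the equations read
\[
\alpha_n\Lambda-q^n\Lambda\alpha_n=\sum_{k=1}^nq^{n-k}A_k\alpha_{n-k},
\qquad
q^{-n}M\beta_n-\beta_nM=\sum_{k=1}^n\beta_{n-k}B_k.
\]
On the left, the $(i,j)$ entries of $\alpha_n$ and $\beta_n$ are
multiplied by $\lambda_j-q^n\lambda_i$ and $q^{-n}\mu_i-\mu_j$. For
$n\geq1$ these numbers are non-zero by \eqref{eqn:generic}, and their
absolute values are bounded below by some $\delta\in(0,1]$. So there are
unique formal solutions. Choose $\rho$ with $\|A_k\|,\|B_k\|\leq\rho^k$
for all $k\geq1$. The ultrametric inequality gives
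$\|\alpha_n\|,\|\beta_n\|\leq(\rho/\delta)^n$ by induction. Thus $\alpha$
and $\beta$ converge, and are invertible, on smaller discs.

The formulas $\alpha=\Phi\circ\sigma^*\alpha\,\Lambda^{-1}$ and
$\sigma^*\beta=x^{-2}M^{-1}\beta\circ\Phi$ enlarge these discs by the
factor $|q|^{-1}$. Repeating this proves the claim, and shows that
$\det\alpha$ and $\det\beta$ have divisors $D_+$ and $D_-$. Hence
$P=\beta\alpha$ satisfies \eqref{eqn:P}.

Conversely, let $P$ satisfy \eqref{eqn:P}. The open sets
$\Omega_0=\bP^1\setminus(\{\infty\}\cup D_+)$ and
$\Omega_\infty=\bP^1\setminus(\{0\}\cup D_-)$ cover $\bP^1$, and $P$ is
invertible on their intersection. So there is a vector bundle $\cE$ with
isomorphisms $\alpha:\cO^2\to\cE$ on $\Omega_0$ and $\beta:\cE\to\cO^2$
on $\Omega_\infty$ such that $\beta\alpha=P$. The formulas
$\alpha=\beta^{-1}P$ and $\beta=P\alpha^{-1}$ extend them across $D_+$
and $D_-$. Set
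\[
\Phi=\alpha\Lambda(\sigma^*\alpha)^{-1}\ \text{ on }\Omega_0,\qquad
\Phi=\beta^{-1}x^2M\,\sigma^*\beta\ \text{ on }\Omega_\infty.
\]
The first expression makes sense because
$\sigma(\Omega_0)\subset\Omega_0$, and the two agree by \eqref{eqn:P}.
The divisor of $\det\Phi$ is $D_+-\sigma^*D_+=\sum_i[x_i]$. With the
bases given by $\alpha$ and $\beta$, we have obtained a framed module for
which \eqref{eqn:solutions} holds. By the uniqueness of $\alpha$ and
$\beta$, the two constructions are mutually inverse and natural in $R$.
\end{proof}

\begin{corollary}
\label{coro:unit}
There are $\gamma,\delta\in\cO(C^{\an})$, homogeneous of degree $-1$,
such that $u\gamma+v\delta=1$.
\end{corollary}

\begin{proof}
Pull back the surjection $(u,v):\cO_U(-1)^{\oplus2}\to\cO_U$ to
$\cM^{\an}$. By Theorems \ref{thm:birkhoff} and \ref{thm:kiehl}, it is
surjective on global sections, so the equation $u\gamma+v\delta=1$ has a
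solution on $\cM^{\an}$. Locally on $U$, we can expand $\gamma$ and
$\delta$ in Laurent series along the fibres $\Gm^3$. The constant terms
do not depend on the trivialization of the torsor. They are therefore
sections of $\cO_U(-1)$ on $U^{\an}$, and they solve the same equation.
\end{proof}

\begin{remark}
\label{rem:density}
By Proposition \ref{prop:cone}, the bundle $\cO_U(-1)$ has no non-zero
algebraic section, so $U$ is not affine. On the other hand,
$[\delta:-\gamma]$ differs everywhere from $[u:v]$, and so defines an
analytic section of the affine variety
$U\times_{\bP^1}(\bP^1\times\bP^1\setminus\text{diagonal})$ over $U$.
Thus $U$ is Stein, and the statement on surfaces that is deduced from
density in \cite{MP23} fails as well.
\end{remark}

\section{The algebraic structures on $\bA^{n,\an}$}

We now construct our variety. Let $\mathfrak a=(u,v)\subset K[u,v,s,t]$,
and let $\mathfrak d$ be the ideal generated by the four partial
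derivatives of $F$. Since $F\in\mathfrak a^2$, we have
$\mathfrak d\subset\mathfrak a$. Since $C$ is smooth, the Nullstellensatz
gives an integer $N\geq2$ such that
\begin{equation}
\label{eqn:N}
\mathfrak a^{N-1}\subset(F)+\mathfrak d^2.
\end{equation}

Cover $Q$ by the affine open sets $Q'=\{w\neq1\}$ and $Q''=\{w\neq0\}$.
On $Q'$ we have $w\in(u,v)$, so that
$Q'\cap Q^\circ=Q'\setminus\{u=v=0\}$. Let
\[
Y'=\{z_1u^N+z_2v^N=F(u,v,s,t)\}\subset Q'\times\bA^2.
\]
Over $Q'\cap Q^\circ$ this is a $\Ga$-torsor, for the action
$(z_1,z_2)\mapsto(z_1+\tau v^N,z_2-\tau u^N)$. See \cite{Br13} for the
affineness problem for torsors of this form. Our torsor is trivial over
the affine open set $Q'\cap Q''$. We choose a trivialization, and use it
to glue $Y'$ to $Q''\times\Ga$. The resulting variety $Y$ is affine over
$Q$, and hence affine.

\begin{definition}
We set $B=\{u=v=w=0\}\subset Y$ and $X=Y\setminus B$.
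\end{definition}

Thus $X$ is a $\Ga$-torsor over $Q^\circ$. In particular, it is a smooth,
geometrically irreducible, quasi-affine variety of dimension $5$. We make
all the choices over the subfield $k_\varpi\subset K$ generated by
$\varpi$, and write $X_\varpi$ when the dependence on $\varpi$ matters.

\begin{proposition}
\label{prop:nonaffine}
The functions $u,v,w$ have no common zero on $X$, but they generate a
proper ideal of $\cO(X)$. In particular, $X$ is not affine.
\end{proposition}

\begin{proof}
The subscheme $X_0=\{z_1=z_2=0\}$ of $X\cap Y'$ is equal to
$C\times_{\bA^4}Q'$. Since $Q'\to\bA^4$ is flat, we have
$\cO(X_0)=\cO(C)\otimes_{K[u,v,s,t]}\cO(Q')$. Hence
\[
\cO(X_0)/(u,v,s,t,w)=\cO(C)/(u,v,s,t),
\]
and this ring is non-zero by Proposition \ref{prop:cone}. So $u,v,w$ do
not generate the unit ideal on $X_0$, and therefore they do not on $X$.
\end{proof}

The main step is to show that the opposite holds analytically.

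\begin{theorem}
\label{thm:unit}
The functions $u,v,w$ generate the unit ideal of $\cO(X^{\an})$.
\end{theorem}

\begin{proof}
We first map a punctured neighbourhood of $B$ to $C$, by the method of
Tougeron \cite[Ch.~III]{To72}. Write $p=(u,v,s,t)$, and let $\nabla$ be
the column of partial derivatives of $F$ at $p$. By \eqref{eqn:N}, in the
ring $\cO(Y')$ we have
\[
F\in\mathfrak a^N\cO(Y')\subset
(F\mathfrak a+\mathfrak a\mathfrak d^2)\,\cO(Y').
\]
So $(1-h)F\in\mathfrak a\mathfrak d^2\cO(Y')$ for some
$h\in\mathfrak a\cO(Y')$. It follows that, on the Zariski neighbourhood
$\{h\neq1\}$ of $B$ in $Y'$,
\[
F=\nabla^{\mathsf T}\varepsilon\,\nabla,
\]
where $\varepsilon$ is a $4\times4$ matrix of regular functions that
vanish on $B$.

Write
$F(p+\xi)=F(p)+\nabla^{\mathsf T}\xi+\xi^{\mathsf T}\Gamma(p,\xi)\,\xi$,
where $\Gamma$ is a matrix of polynomials. For any $4\times4$ matrix
$\eta$ we then have
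\[
F(p+\eta\nabla)=
\nabla^{\mathsf T}\bigl(\varepsilon+\eta+\Psi(p,\eta)\bigr)\nabla,
\qquad
\Psi(p,\eta)=\eta^{\mathsf T}\,\Gamma(p,\eta\nabla)\,\eta.
\]
The entries of $\Psi$ are polynomials in the entries of $\eta$, without
terms of degree $<2$. Their coefficients are polynomials in $p$; let
$m(p)$ be the maximum of $1$ and of the absolute values of these
coefficients.

Regard $(p,\varepsilon)$ for a moment as a point of
$(\bA^4\times\bA^{16})^{\an}$, and consider the open set where
$m(p)|\varepsilon|<1$. There the map
$\eta\mapsto-\varepsilon-\Psi(p,\eta)$ preserves the ball
$|\eta|\leq|\varepsilon|$, and contracts it by the factor
$m(p)|\varepsilon|$. Its iterates, starting from $0$, converge locally
uniformly to an analytic fixed point $\eta$ with
$|\eta|\leq|\varepsilon|$. Pulling back, we obtain an open neighbourhood
$T$ of $B^{\an}$ in $(Y')^{\an}$ and a morphism
\[
r=p+\eta\nabla:T\to\bA^{4,\an},\qquad F\circ r=0.
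\]
Since $\mathfrak d\subset\mathfrak a$ and $\eta$ vanishes on $B^{\an}$,
we have $(r^*u,r^*v)=(u,v)(1+\nu)$ for a $2\times2$ matrix $\nu$ that
vanishes on $B^{\an}$. After shrinking $T$, we may assume that $1+\nu$ is
invertible. Then $r$ maps $T\setminus B^{\an}$ to $C^{\an}$. By Corollary
\ref{coro:unit}, there are analytic functions $f,g$ on
$T\setminus B^{\an}$ such that $uf+vg=1$.

It remains to make this relation global. The open sets $X^{\an}$ and $T$
cover $Y^{\an}$, their intersection is $T\setminus B^{\an}$, and
$H^1(Y^{\an},\cO)=0$. Hence $f=f'+f''$ and $g=g'+g''$, with
$f',g'\in\cO(X^{\an})$ and $f'',g''\in\cO(T)$. The functions
\[
1-uf'-vg'\ \text{ on }X^{\an},\qquad uf''+vg''\ \text{ on }T
\]
glue to a function $\varphi\in\cO(Y^{\an})$. It is a section of the ideal
sheaf generated by $u,v,w$: this is clear on $T$, and on $X^{\an}$ that
sheaf is the unit ideal. By Theorem \ref{thm:kiehl}, it follows that
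$\varphi\in(u,v,w)\,\cO(Y^{\an})$. Since $1=\varphi+uf'+vg'$ on
$X^{\an}$, the proof is complete.
\end{proof}

We can now answer the question of the introduction.

\begin{theorem}
\label{thm:main}
Let $n\geq6$. Then $X\times\bA^{n-5}$ is a smooth quasi-affine variety
that is not affine, and
\[
(X\times\bA^{n-5})^{\an}\cong\bA^{n,\an}.
\]
\end{theorem}

\begin{proof}
The variety is not affine by Proposition \ref{prop:nonaffine}. For the
isomorphism we may assume that $n=6$. Following Danielewski \cite{Da89},
we form the fibre product
\[
\widehat X=W\times_{Q^\circ}X,
\]
where $W$ is as in Proposition \ref{prop:winkelmann}. Both projections
are $\Ga$-torsors. Since $W\cong\bA^5$ is affine, the torsor
$\widehat X\to W$ is trivial, and $\widehat X\cong\bA^6$.

On the other hand, Theorem \ref{thm:unit} gives
$f_1,f_2,f_3\in\cO(X^{\an})$ with $uf_1+vf_2+wf_3=1$. By Proposition
\ref{prop:winkelmann}, the action of $\tau\in\Ga$ on the torsor
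$\widehat X\to X$ adds $\tau$ to the analytic function
$f_1y_1+f_2y_2+f_3y_3$. This function therefore trivializes the torsor,
and $\widehat X^{\an}\cong X^{\an}\times\bA^{1,\an}$.
\end{proof}

\begin{corollary}
There is an algebraic action of $\Ga$ on $\bA^7$ that is conjugate to a
translation by an analytic automorphism, but not by an algebraic one.
\end{corollary}

\begin{proof}
Take the action on $\widehat X\times\bA^1\cong\bA^7$ that makes it a
torsor over $X\times\bA^1$. Analytically, this is the trivial torsor over
$\bA^{6,\an}$. Algebraically, the quotient is not affine.
\end{proof}

\begin{example}
Let $\varpi\geq2$ be an integer. Then $X_\varpi\times\bA^1$ is a
non-affine variety over $\mathbb Q$, and its analytification over
$\mathbb Q_p$ is $\bA^{6,\an}$ for every prime $p$ that divides $\varpi$.
\end{example}

Next we show that the algebraic structure does depend on $\varpi$.

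\begin{theorem}
\label{thm:many}
Let $n\geq6$. Then there is a set of pairwise non-isomorphic non-affine
varieties over $K$, of the same cardinality as $K$, all of which have
analytification $\bA^{n,\an}$.
\end{theorem}

\begin{proof}
The field $K$ is uncountable, and it is generated by the elements
$\varpi$ with $0<|\varpi|<1$. These elements therefore contain a
transcendence basis over the prime field, of the same cardinality as $K$.
Let $\varpi\neq\varpi'$ belong to such a basis, and assume that
\[
X_\varpi\times\bA^{n-5}\cong X_{\varpi'}\times\bA^{n-5}
\]
over $K$.

Consider the $\varpi$-adic absolute value of the rational function field
$k_{\varpi'}(\varpi)$, which is trivial on $k_{\varpi'}$. Extend it to a
new absolute value on $K$, and let $K'$ be the completion. By Theorem
\ref{thm:main}, applied to $K'$ and $\varpi$, both varieties have
analytification $\bA^{n,\an}$ over $K'$. By Theorem \ref{thm:kiehl}, the
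functions $u,v,w$ of $X_{\varpi'}$ then generate the unit ideal
analytically over $K'$. By Proposition \ref{prop:trivial}, they also
generate the unit ideal of $\cO(X_{\varpi'})$. This contradicts
Proposition \ref{prop:nonaffine}.
\end{proof}

We end by showing that the analytification does not determine a smooth
variety even among affine varieties.

\begin{theorem}
\label{thm:affine}
There are smooth affine varieties $V_1,V_2$ of dimension $7$ over $K$
such that $V_1^{\an}\cong V_2^{\an}$, while $V_1\times\bA^m$ and
$V_2\times\bA^m$ are non-isomorphic for every $m\geq0$, even over an
algebraic closure of $K$.
\end{theorem}

\begin{proof}
Put $V_1=V\times\bA^2$. It is smooth of dimension $7$ by Theorem
\ref{thm:birkhoff}. The complement of the diagonal in $\bP^1\times\bP^1$
is affine, and it is a torsor over $\bP^1$ under $\cO(-2)$. Hence there
is an affine torsor $\Sigma\to\bP^1$ under $\cO(-2)\oplus\cO(2)$. Put
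$V_2=\cM\times_{\bP^1}\Sigma$. It is smooth, and it is affine because
$\cM\to\bP^1$ is an affine morphism.

On $\cM^{\an}\cong V^{\an}$, the torsor $V_2\to\cM$ has a section by
Theorem \ref{thm:kiehl}. For the same reason, the exact sequence
$0\to\cO(-2)\to\cO^2\to\cO(2)\to0$ given by $u^2,v^2$ splits there. Hence
$V_2^{\an}\cong\cM^{\an}\times\bA^{2,\an}\cong V_1^{\an}$.

We now compute classes, over an algebraic closure of $K$. By Proposition
\ref{prop:cone},
\[
[V_2]=\bL^2(\bL-1)^3(\bL^2+6\bL+1).
\]
Let $(P,\kappa)\in V$. If one of $P_{11},P_{12}$ were zero, the divisor
of the other would be of the form $[x_k]+[x_l]$, contrary to
\eqref{eqn:generic}. So the first row of $P$ defines a point of
$|L_{11}|\times|L_{12}|\cong\bP^1\times\bP^1$. Since
$L_{11}\not\cong L_{12}$, the common part $D$ of two divisors in these
pencils has degree at most $1$. For the same reason, the morphism
$E\to|L_{11}|\times|L_{12}|$ given by the two pencils is a closed
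embedding. Its image is the locus where $D\neq0$.

For a fixed first row, consider the linear map
\[
(P_{21},P_{22})\mapsto P_{11}P_{22}-P_{12}P_{21}
\]
between spaces of dimension $4$. Its kernel is
$H^0\bigl(E,L(0,\mu_1/\mu_2)(D)\bigr)$. If $D=0$, this is zero by
\eqref{eqn:generic}, so that $\kappa$ determines a unique second row. If
$D=[e]$, the kernel is a line, and the image consists of the sections
that vanish at $e$. In this case the possible second rows form an affine
line if $e$ is one of the four points $x_i$, and there are none
otherwise. Taking into account $\kappa$ and the scalings of $P_{11}$ and
$P_{12}$, we get
\[
[V]=(\bL-1)^3\bigl((\bL+1)^2-[E]+4\bL\bigr).
\]
Therefore
\[
[V_2\times\bA^m]-[V_1\times\bA^m]=\bL^{m+2}(\bL-1)^3[E].
\]
Over any field, there is a ring homomorphism from the Grothendieck ring
to a polynomial ring over $\bZ$ that sends a smooth projective variety to
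its $\ell$-adic Poincar\'e polynomial (see \cite[Ch.~2, \S3]{CNS18}). It
sends each factor on the right to a non-zero polynomial. Hence the two
classes are different, and the two varieties are not isomorphic.
\end{proof}

\end{document}
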